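\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{corollaryx}{Corollary}
\renewcommand{\thecorollaryx}{\Alph{corollaryx}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathbf{e}}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\title{\textbf{Biasymptotically quasiperiodic solutions of the $N$-body problem: capture and rearrangement with positive probability}}
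\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 2022, D. Scarcella constructed asymptotically quasiperiodic solutions for Hamiltonians whose perturbation decays polynomially in time. His motivating example was a planetary system visited by a comet.

We treat the full Newtonian $N$-body problem, in the plane and in space, for every $N$ and all positive masses. Take two partitions of the bodies into clusters, and assume that some nonempty proper set of bodies is a union of clusters in both. We prove that a set of initial conditions of positive measure gives motions which split according to the first partition in the past and the second in the future, every cluster converging to a quasiperiodic solution. Thus one passing body of any mass can rearrange a system in any prescribed way. Moreover, $N$ free bodies can be permanently captured, with positive probability, into any collection of at least two clusters.
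\end{abstract}

\section{Introduction}

KAM theory provides sets of positive measure of quasiperiodic solutions of the planetary problem~\cite{Arn63,Fe04,CP11b}. These solutions are bound at all times. The present paper is about how bound systems are created and destroyed. We look for motions that split into quasiperiodic subsystems both as $t\to-\infty$ and as $t\to+\infty$, with different subsystems at the two ends.

Let $d\in\{2,3\}$, $N\ge2$ and $m_1,\dots,m_N>0$. The equations of motion are
\begin{equation}\label{newton}
\dot x_i=v_i,\qquad \dot v_i=\sum_{j\ne i}m_j\frac{x_j-x_i}{|x_j-x_i|^3},\qquad x_i,v_i\in\R^d .
\end{equation}
Let $\cP$ be a partition of $\{1,\dots,N\}$. Its elements are called clusters. A cluster $P$ has mass $m_P$, centre of mass $X_P$ and velocity $V_P=\dot X_P$. The \emph{internal state} of the system is
\[
z=(x_i-X_P,\ v_i-V_P)_{P\in\cP,\ i\in P}.
\]
It belongs to a symplectic vector space $\cZ$ of dimension $2n$, where $n=d(N-|\cP|)$. We denote by $H_\cP$ the Hamiltonian on $\cZ$ obtained by discarding all interactions between different clusters. A solution of $H_\cP$ is quasiperiodic if it has the form $\varphi(\omega t)$, with $\varphi$ a smooth map from a torus to the collision-free part of $\cZ$.

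\begin{definition}
A solution of~\eqref{newton}, defined for all large $t$, is asymptotically quasiperiodic of type $\cP$ if the velocities $V_P(t)$ have pairwise distinct limits as $t\to+\infty$, and there is a quasiperiodic solution $\zeta$ of $H_\cP$ such that
\[
|z(t)-\zeta(t)|=O(1/t).
\]
\end{definition}

\begin{definition}
A collision-free solution $x(t)$, $t\in\R$, is biasymptotically quasiperiodic of type $(\cP^-,\cP^+)$ if $x(\pm t)$ is asymptotically quasiperiodic of type $\cP^\pm$. The set of initial conditions of such solutions is denoted by $\mathcal S(\cP^-,\cP^+)$.
\end{definition}

We ask which of these sets have positive Lebesgue measure. The question joins two lines of work.

The first goes back to Chazy's classification of the final motions of three bodies~\cite{Cha22}. Schmidt, Sitnikov and Alekseev showed that capture and exchange occur on open sets; see~\cite{Ale56} and the survey~\cite{Ale81}. In these examples the bound clusters are binaries, and a binary remains bound under an open condition on its energy. No such criterion is available for a cluster of three or more bodies, whose known stable motions fill Cantor-like sets. For general $N$, Marchal and Saari~\cite{MS76} describe the possible expansions into clusters. Existence and scattering theorems mostly concern motions in which all mutual distances diverge~\cite{MV20,DMMY,FKM21}. Baldom\'a, Fontich and Mart\'in~\cite{BFM} construct planar motions in which bodies escape parabolically from a KAM torus. These motions form manifolds of positive codimension.

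The second line is non-autonomous KAM theory. Fortunati and Wiggins~\cite{FW14} and Canadell and de la Llave~\cite{CdlL15} found orbits asymptotic to an invariant torus when the perturbation decays exponentially. Scarcella~\cite{Sca1} reached polynomial decay. He also obtained biasymptotic orbits for perturbations of integrable and near-integrable Hamiltonians~\cite{Sca3}, and treated lower-dimensional tori with Trujillo~\cite{ST26}. In~\cite{Sca2} he considered the planar three-body problem perturbed by a body with prescribed motion. The orbits found there are asymptotic in one time direction, and in a weak sense which does not give convergence to a quasiperiodic solution.

Here we prove that $\mathcal S(\cP^-,\cP^+)$ has positive measure whenever $\cP^-$ and $\cP^+$ refine a common partition into two sets. There is no condition on the number of bodies or on the masses, and the interaction is not small. To our knowledge, permanent capture with positive probability into a quasiperiodic cluster of more than two bodies had not been proved for any choice of masses.

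\section{Results}

\begin{theoremx}\label{ThmA}
Let $d\in\{2,3\}$, $N\ge2$ and $m_1,\dots,m_N>0$. Let $\cP^-$ and $\cP^+$ be partitions of $\{1,\dots,N\}$. Assume that some nonempty proper subset $A$ is a union of clusters of $\cP^-$ and also a union of clusters of $\cP^+$. Then $\mathcal S(\cP^-,\cP^+)$ contains a Borel set of positive Lebesgue measure in $\R^{2dN}$.
\end{theoremx}

The theorem settles two natural cases completely. Let $\cP_{\rm free}$ be the partition into single bodies.

\begin{corollaryx}\label{CorA}
Let $d$, $N$ and the masses be as above.
\begin{enumerate}
\item (A passing body.) Let $\mathcal Q^-$ and $\mathcal Q^+$ be any two partitions of $\{1,\dots,N-1\}$, and let $\cP^\pm=\mathcal Q^\pm\cup\{\{N\}\}$. Then $\mathcal S(\cP^-,\cP^+)$ contains a set of positive measure.
\item (Capture and disintegration.) If $\cP$ has at least two clusters, then $\mathcal S(\cP_{\rm free},\cP)$ and $\mathcal S(\cP,\cP_{\rm free})$ contain sets of positive measure. If $\cP$ has one cluster, both sets have measure zero.
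\end{enumerate}
\end{corollaryx}

For example, a comet of arbitrarily small mass can meet any number of free stars and leave them bound together forever. It can also dissolve a quasiperiodic system, or redistribute the members of several such systems.

The motions that we construct have large positive energy, and their limit clusters are hierarchical. Theorem~\ref{ThmA} says nothing about pairs of partitions with no common set $A$, such as the exchange $\{12\}\{3\}\to\{1\}\{23\}$ in the absence of a fourth body.

The second result concerns one time direction, but allows any Lagrangian torus, with no arithmetic or non-degeneracy condition. A solution is called hyperbolic if the velocities have pairwise distinct limits.

\begin{theoremx}\label{ThmB}
Let $\cP$ have at least two clusters. Let $\varphi:\T^n\to\cZ$ be a smooth collision-free Lagrangian embedding, and let $\omega\in\R^n$ be such that $\varphi(q+\omega t)$ is a solution of $H_\cP$ for all $q$. Let $\bar X(t)$ be a hyperbolic solution for the point masses $m_P$, $P\in\cP$. Then, for every $q_0\in\T^n$, there is a solution of~\eqref{newton} such that, as $t\to+\infty$,
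\[
z(t)=\varphi(q_0+\omega t)+O(t^{-1}),\qquad X(t)=\bar X(t)+O(t^{-2}),\qquad V(t)=\dot{\bar X}(t)+O(t^{-3}).
\]
\end{theoremx}

This applies to the planar three-body tori of~\cite{Fe02} used in~\cite{Sca2}. When the comet obeys Newton's equations, it gives convergence to a quasiperiodic solution, phases included.

\section{Asymptotic KAM tori for separating clusters}\label{SecTori}

The letter $C$ denotes constants that may change from line to line. Unless stated otherwise, they depend only on $N$ and the masses. In the variables $(X,V,z)$ the phase space is a symplectic product, and the Hamiltonian is $H_{\rm ext}+H_\cP+R$. Here $H_{\rm ext}$ describes point masses $m_P$ placed at $X_P$. With $\xi_i=x_i-X_P$ for $i\in P$,
\[
R=\sum_{\{P,Q\},\,P\ne Q}\ \sum_{i\in P,\,j\in Q}m_im_j\left(\frac1{|X_P-X_Q|}-\frac1{|X_P-X_Q+\xi_i-\xi_j|}\right).
\]
Since $\sum_{i\in P}m_i\xi_i=0$, the function $R$ has no constant or linear term in $\xi$. If the centres are at mutual distances at least $r\ge4|\xi|$, Taylor's formula gives
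\begin{equation}\label{tidal}
|\partial_zR|\le C|\xi|r^{-3},\qquad |\partial_XR|\le C|\xi|^2r^{-4}.
\end{equation}
So the internal motion of linearly separating clusters is perturbed at the rate $t^{-3}$, which lies in the range of~\cite{Sca1}. The next proposition is a finite-time form of the estimate of that paper, coupled with the motion of the centres.

\begin{definition}
Let $\Lambda\ge1$. A $\Lambda$-chart of frequency $\omega$ is a collision-free symplectic embedding $\Psi:\{(q,p)\in\T^n\times\R^n:|p|\le1/\Lambda\}\to\cZ$ such that
\[
|\Psi|_{C^1}\le\Lambda,\qquad |\partial_q(H_\cP\circ\Psi)|\le\Lambda|p|^2,\qquad |\partial_p(H_\cP\circ\Psi)-\omega|\le\Lambda|p|.
\]
\end{definition}

\begin{proposition}\label{backward}
For every $\beta>0$ there is $C$, depending also on $\beta$, with the following property. Let $\Psi$ be a $\Lambda$-chart, $q_0\in\T^n$ and $T\ge T_0\ge C\Lambda^4$. Let $\bar X$ be a solution of $H_{\rm ext}$ with $|\bar X_P-\bar X_Q|\ge\beta t$ for $t\ge T_0$ and $P\ne Q$. Then the solution of~\eqref{newton} with
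\[
(X,V,z)(T)=\big(\bar X(T),\dot{\bar X}(T),\Psi(q_0+\omega T,0)\big)
\]
exists on $[T_0,T]$. On this interval $z=\Psi(q,p)$, and
\begin{equation}\label{backest}
|p|+|X-\bar X|+t|V-\dot{\bar X}|\le \frac{C\Lambda^2}{t^{2}},\qquad |z-\Psi(q_0+\omega t,0)|\le \frac{C\Lambda^4}{t}.
\end{equation}
\end{proposition}

\begin{proof}
Follow the solution backward from $T$ as long as $|p|\le t^{-3/2}$ and $|X-\bar X|\le t^{-1}$. It then lies in the chart, $|\xi|\le\Lambda$, and the centres are at distances at least $\beta t/2$. In particular it stays away from collisions. By~\eqref{tidal},
\begin{align*}
|\dot p|&\le\Lambda|p|^2+C\Lambda^2t^{-3}\le C\Lambda^2t^{-3},\\
|\ddot X-\ddot{\bar X}|&\le Ct^{-3}|X-\bar X|+C\Lambda^2t^{-4}\le C\Lambda^2t^{-4}.
\end{align*}
Integration from $T$ gives the first estimate in~\eqref{backest}. If $T_0/\Lambda^4$ is large, it improves both assumed bounds, which therefore hold down to $T_0$. Finally,
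\[
|\dot q-\omega|\le\Lambda|p|+C\Lambda^2t^{-3}\le C\Lambda^3t^{-2}.
\]
Hence $|q-q_0-\omega t|\le C\Lambda^3/t$, and the second estimate follows.
\end{proof}

\section{Proof of Theorem \ref{ThmA}}

\subsection{Outline of the Proof of Theorem \ref{ThmA}}

We have to intersect two sets, defined by the past and by the future, neither of which is known to be open. We do so by comparing volumes. All scales are powers of one small parameter $\eps$.

We place the bodies on a line, at rapidly increasing distances. For either partition, suitable velocities perpendicular to the line put every cluster in a region that is filled by KAM tori, up to a set smaller than any power of $\eps$. We show that this estimate survives the interaction with the other clusters over an infinite time.

To pass from the first set of velocities to the second, we send the complement $B$ of $A$ along the line at very high speed. Each body of $B$ passes close to each body of $A$, and they exchange a transverse impulse. Every impulse changes the later impact parameters, so the encounters are strongly coupled. A variational principle for the impulses shows that the required change of velocities can nevertheless be realized.

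The orbits that perform this change fill a set whose volume is at least a fixed power of $\eps$. This is more than the two exceptional sets can cover.

\subsection{Preliminary Settings}

A quantity depending on $\eps$ is \emph{moderate} if it is bounded by some fixed power of $1/\eps$ for small $\eps$. We write $\cT_\rho=\{(\theta,I)\in\T^n\times\R^n:|I|_\infty\le\rho\}$.

\begin{definition}\label{stable}
A family $z^\eps\in\cZ$ is stable with exponent $c\ge1$ if the following holds, with $\rho=\eps^c$. For every $M$ and all $\eps<\eps_0(M)$, there is a collision-free real analytic symplectic embedding $\Phi:\cT_\rho\to\cZ$ such that:
\begin{itemize}
\item[(S1)] $z^\eps\in\Phi(\T^n\times\{0\})$, $|\Phi|_{C^1}\le\eps^{-c}$ and $|H_\cP\circ\Phi|_{C^3}\le\eps^{-c}$.
\item[(S2)] $|\partial_\theta(H_\cP\circ\Phi)|\le\eps^M$.
\item[(S3)] There is a compact set $K\subset\cT_{\rho/2}$ with $\meas(\cT_{\rho/2}\setminus K)\le\eps^M$. Each point of $K$ lies on a Lagrangian invariant torus
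\[
q\mapsto(q+u(q),\,I_0+w(q))
\]
of $H_\cP\circ\Phi$, on which $\dot q$ is constant. The functions $u,w$ are holomorphic and bounded by $\eps^M$ on $|\operatorname{Im}q|<\rho$.
\end{itemize}
\end{definition}

It is essential that $c$ does not depend on $M$. The exponent may always be increased. If the internal state of each cluster is stable, then so is $z^\eps$, by taking products. Since $\Phi$ is symplectic, $|(D\Phi)^{-1}|\le C\eps^{-c}$.

For a torus as in (S3), the map
\begin{equation}\label{chart}
\Psi(q,p)=\Phi\big(q+u(q),\ I_0+w(q)+(\mathrm{Id}+Du(q))^{-T}p\big)
\end{equation}
is symplectic, because the torus is Lagrangian. Invariance gives $H_\cP\circ\Psi=\mathrm{const}+\omega\cdot p+O(|p|^2)$. If $M>5c$, then $u$ and $w$ are small in $C^4$ by Cauchy's estimates. By (S1), $\Psi$ is then a $\Lambda$-chart with $\Lambda=\eps^{-c-1}$.

We fix a unit vector $\e\in\R^d$ and put
\[
s_i=\eps^{-2\cdot3^i},\qquad i=1,\dots,N.
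\]

\begin{proposition}\label{hier}
For every nonempty $P\subset\{1,\dots,N\}$ there are moderate velocities $w_i\in\e^\perp$, $i\in P$, with $\sum m_iw_i=0$, such that the internal state of the cluster $(s_i\e,w_i)_{i\in P}$ is a stable family.
\end{proposition}

The proof is a normal form computation, given in Appendix~\ref{AppB}.

\subsection{Outgoing clusters}

\begin{proposition}\label{outgoing}
Let $\gamma^\eps=(x^\eps,v^\eps)$ be a moderate family of states whose internal states are stable with exponent $c$. Put $\kappa=2c+1$. Assume that, whenever $i\in P$, $j\in Q$ and $P\ne Q$,
\begin{equation}\label{out}
|x^\eps_i-x^\eps_j|\ge1,\qquad |V^\eps_P-V^\eps_Q|\ge\eps^{-\kappa},\qquad (x^\eps_i-x^\eps_j)\cdot(V^\eps_P-V^\eps_Q)\ge0 .
\end{equation}
Then, for every $M$ and all small $\eps$, the points of the ball of radius $\eps^\kappa$ about $\gamma^\eps$ give asymptotically quasiperiodic solutions of type $\cP$, except for a Borel set of measure at most $C\eps^M$.
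\end{proposition}

\begin{proof}
We may take $M$ large. Put $W=\eps^{-\kappa}$ and $T_0=\eps^{-M}$, and use Definition~\ref{stable} with $2M$ in place of $M$. For small $\eta\ge0$, let $\cD_\eta$ be the set of states with
\[
z\in\Phi(\cT_{\rho/4+\eta}),\qquad |V_P-V_P^\eps|\le1+\eta,\qquad |X_P-T_0V_P-X_P^\eps|\le1+\eta\quad(P\in\cP).
\]
The coordinates $(\theta,I,X-T_0V,V)$ have a constant Jacobian, which depends only on the masses. Hence
\begin{equation}\label{collar}
\meas(\cD_\eta\setminus\cD_0)\le C\eta .
\end{equation}

\emph{Step 1. At time $T_0$ the whole ball lies in $\cD_0$.}
By the bound on $(D\Phi)^{-1}$, segments of length $C\eps^\kappa$ starting at $z^\eps$ lift through $\Phi$. So every point of the ball has $|I|\le C\eps^{c+1}$. As long as $|I|_\infty\le\rho/4$ and $|V_P-V_P^\eps|\le1$, we have $|v_i-V^\eps_P|\le2\eps^{-c}$ for $i\in P$. By~\eqref{out}, bodies of different clusters then satisfy
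\[
|x_i-x_j|\ge\frac{1+Wt}{\sqrt2}-2\eps^\kappa-4\eps^{-c}t\ge\frac{1+Wt}2 .
\]
Together with (S2), this gives
\[
|\dot V_P|\le C(1+Wt)^{-2},\qquad |\dot I|\le\eps^{2M}+C\eps^{-c}(1+Wt)^{-2}.
\]
Thus $|V_P-V_P^\eps|\le C\eps^\kappa$ and $|I|\le C\eps^{c+1}$ up to time $T_0$. The derivative of $X_P-tV_P$ is $-t\dot V_P$. Its integral over $[0,T_0]$ is at most $CW^{-2}\log(1+WT_0)$, which tends to $0$. This proves the claim.

\emph{Step 2. Most points of $\cD_0$ reach $K$ at arbitrarily late times.}
Let $K_0$ be the set of points of $\cD_0$ with $z\in\Phi(K)$. Given $(X,V,z)\in K_0$, let $\bar X$ be the solution of $H_{\rm ext}$ with data $(X,V)$ at time $T_0$. We have $|X^\eps|\le T_0$, since $M$ is large. So the free motion with these data has mutual distances at least $(W-C)t$ for $t\ge T_0$. As long as $|\bar X_P-\bar X_Q|\ge t$, the velocities $\dot{\bar X}_P$ change by at most $C/T_0$. Therefore $|\bar X_P-\bar X_Q|\ge t$ for all $t\ge T_0$.

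For an integer $T\ge T_0$, let $\Omega_T(X,V,z)$ be the state at time $T_0$ of the solution of~\eqref{newton} whose state at time $T$ is $(\bar X(T),\dot{\bar X}(T),z)$. This is a variant of the finite-time M\o ller map of classical scattering theory~\cite{Hun68}. Apply Proposition~\ref{backward} in the chart~\eqref{chart} of the torus through $z$. It shows that $\Omega_T$ is defined on $K_0$. It also shows that $\Omega_T$ changes each of $I$, $V$ and $X-T_0V$ by at most
\[
2\eps^{2M}+C\Lambda^2T_0^{-2}\le\eta:=\eps^M .
\]
So the compact set $E_T=\Omega_T(K_0)$ lies in $\cD_\eta$. As a composition of Hamiltonian flows, $\Omega_T$ is injective and preserves volume. By (S3) and~\eqref{collar}, $\meas(\cD_\eta\setminus E_T)\le C\eps^M$, uniformly in $T$. Let $E$ be the set of points that belong to infinitely many $E_T$. Fatou's lemma gives
\[
\meas(\cD_\eta\setminus E)\le C\eps^M .
\]

\emph{Step 3. Points of $E$ are asymptotically quasiperiodic.}
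Keep $\eps$ fixed, and consider a solution that lies in $E$ at time $T_0$. It exists for all later times, and $|\dot V_P|\le Ct^{-2}$. So the velocities $V_P$ converge, and their limits differ by at least $W-C$. For infinitely many $T$, estimate~\eqref{backest} gives
\[
|z(t)-\Phi\circ\varphi_T(q_T+\omega_Tt)|\le C\Lambda^4/t,\qquad T_0\le t\le T,
\]
where $\varphi_T$ is one of the tori in (S3) and $\omega_T$ is its frequency. The $\omega_T$ are bounded. By Montel's theorem, $(\varphi_T,q_T,\omega_T)$ converges along a subsequence. The limit defines a quasiperiodic solution $\zeta$ with $|z(t)-\zeta(t)|\le C\Lambda^4/t$ for all $t\ge T_0$.

The flow from time $0$ to time $T_0$ preserves volume, so the three steps prove the proposition.
\end{proof}

\subsection{The limit problem}

Let $B$ be the complement of $A$. Put $\sigma_i=0$ for $i\in A$ and $\sigma_i=1$ for $i\in B$. The indices $a$ and $b$ will always range over $A$ and $B$. For a large speed $U$, we write
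\begin{equation}\label{scaling}
\tau=Ut,\qquad x_i=(s_i+\sigma_i\tau)\e+\frac{Z_i(\tau)}U,\qquad v_i=\sigma_iU\e+Z_i'(\tau).
\end{equation}
Then~\eqref{newton} becomes
\begin{equation}\label{Zeq}
Z_i''=\frac1U\sum_{j\ne i}m_j\frac{x_j-x_i}{|x_j-x_i|^3}.
\end{equation}
We work on the interval $|\tau|\le S:=s_N$. Body $b$ passes body $a$ at about the time $\tau_{ab}=s_a-s_b$. For small $\eps$, these times are at distance at least $1$ from one another and from $\pm S$.

In the limit $U\to\infty$, each passage is described by the classical impulse approximation.

\begin{definition}
A broken motion is a family of continuous piecewise affine maps $Y_i:[-S,S]\to\e^\perp$ such that $D_{ab}:=Y_b(\tau_{ab})-Y_a(\tau_{ab})\ne0$, and whose only velocity jumps are
\begin{equation}\label{jump}
m_a[Y_a']=-m_b[Y_b']=2m_am_b\frac{D_{ab}}{|D_{ab}|^2}\qquad\text{at }\tau=\tau_{ab}.
\end{equation}
\end{definition}

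Variational descriptions of polygonal high-energy limits appear in~\cite{FKM17}, where the bodies collide exactly and the unknowns are the collision points. Here the impact parameters survive in the limit, and we take the impulses as unknowns.

\begin{lemma}\label{broken}
Let $w_i^\pm\in\e^\perp$ be moderate, and put $\Delta_i=m_i(w_i^+-w_i^-)$. Assume that $\sum_i\Delta_i=0$, and that
\begin{equation}\label{cut}
\Big|\sum_{i\in\Sigma}\Delta_i\Big|\ge\delta\qquad\text{for all nonempty }\Sigma\subsetneq\{1,\dots,N\},
\end{equation}
with $1/\delta$ moderate. Then there is a broken motion with $Y_i'(\pm S)=w_i^\pm$ for which $\sup|Y_i|$, $\sup|Y_i'|$ and $|D_{ab}|^{-1}$ are moderate.
\end{lemma}

\begin{proof}
\textit{Existence.} Let $\mathcal J$ be the affine space of families $J=(J_{ab})$, $J_{ab}\in\e^\perp$, such that
\[
\sum_bJ_{ab}=\Delta_a,\qquad \sum_aJ_{ab}=-\Delta_b .
\]
It has a moderate element, because $\sum\Delta_i=0$. We can choose such an element $J^0$ with all $|J^0_{ab}|^{-1}$ moderate as well. If $A$ or $B$ is a single body, this follows from~\eqref{cut}. Otherwise, take nonzero numbers $\alpha_a,\beta_b$ with $\sum\alpha_a=\sum\beta_b=0$, and add $\alpha_a\beta_b$ times a large moderate vector.

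For $J\in\mathcal J$, define
\[
w_a(\tau)=w_a^-+\frac1{m_a}\sum_{b:\,\tau_{ab}<\tau}J_{ab},\qquad
w_b(\tau)=w_b^--\frac1{m_b}\sum_{a:\,\tau_{ab}<\tau}J_{ab},
\]
so that $w_i(\pm S)=w_i^\pm$. Consider the functional
\[
\mathcal F(J)=\frac12\sum_im_i\int_{-S}^S|w_i|^2d\tau-2\sum_{a,b}m_am_b\log|J_{ab}|.
\]
The function $w_a$ is constant on a unit interval on each side of $\tau_{ab}$. Hence
\begin{equation}\label{coercive}
\mathcal F(J)\ge C^{-1}|J|^2-C|J|.
\end{equation}
Moreover $\mathcal F\to+\infty$ when some $J_{ab}\to0$. So $\mathcal F$ has a minimizer on $\mathcal J$, with all $J_{ab}\ne0$. At the minimizer there are Lagrange multipliers $y_i\in\e^\perp$ such that
\[
\int_{\tau_{ab}}^S(w_a-w_b)\,d\tau-2m_am_b\frac{J_{ab}}{|J_{ab}|^2}=y_a-y_b .
\]
Put $Y_i(\tau)=y_i-\int_\tau^Sw_i$. The last equation says that $D_{ab}=2m_am_bJ_{ab}/|J_{ab}|^2$. This is equivalent to $J_{ab}=2m_am_bD_{ab}/|D_{ab}|^2$, which is~\eqref{jump}.

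\textit{Estimates.} By~\eqref{coercive} and $\mathcal F(J)\le\mathcal F(J^0)$, the minimizer is moderate. So are $Y_i'$ and $|D_{ab}|^{-1}$. The sum in~\eqref{cut} is a signed sum of the $J_{ab}$ over the pairs with exactly one member in $\Sigma$. Therefore the pairs with $|J_{ab}|\ge\delta/N^2$ form a connected graph on $\{1,\dots,N\}$. For these pairs $D_{ab}$ is moderate, hence so is $\sup|Y_a-Y_b|$. After a common translation, all the $Y_i$ are moderate.
\end{proof}

\subsection{The encounter}

Given a broken motion and a solution of~\eqref{Zeq}, let
\[
\mathcal E(\tau)=\max_i\big(|Z_i-Y_i|+|Z_i'-Y_i'|\big)(\tau).
\]

\begin{lemma}\label{encounter}
Let $\Lambda\ge1$ be an upper bound for $S$, $|Y_i|$, $|Y_i'|$ and $|D_{ab}|^{-1}$, and let $U\ge(C\Lambda)^C$ with $C$ large. Every solution with $\mathcal E(-S)\le U^{-1/2}$ is collision-free on $[-S,S]$ and satisfies $\mathcal E(S)\le U^{-1/4}$.
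\end{lemma}

\begin{proof}
Put $h=U^{-1/2}$, and call $|\tau-\tau_{ab}|\le h$ the window of the pair $(a,b)$. We argue as long as all $|Z_i|\le2\Lambda$; the estimates below show that this bound is never reached. Two bodies of $A$, or of $B$, are then at distance at least $1/2$. Outside its window, the pair $(a,b)$ is at distance at least $|\tau-\tau_{ab}|/2$. The total contribution of all these interactions to $\int|Z_i''|$ is at most
\[
CU^{-1}(S+h^{-1})\le Ch .
\]
So an error $\mathcal E\le\eta$, with $\eta\ge h$, grows to at most $C\Lambda\eta$ on an interval between windows.

Suppose now that $\mathcal E\le\eta$ at the start of the window of $(a,b)$, where $h\le\eta\le U^{-1/4}$. Write
\[
D=D_{ab},\quad s=\tau-\tau_{ab},\quad f=Z_b-Z_a-D,\quad r=(s^2+|D|^2/U^2)^{1/2}.
\]
Then $x_b-x_a=s\e+(D+f)/U$. While $|f|\le|D|/2$, this vector has length at least $r/2$. We have
\[
\frac1U\int_\R\frac{ds}{r^2}=\frac\pi{|D|}\le\pi\Lambda,\qquad \frac1{U^2}\int_\R\frac{ds}{r^3}=\frac2{|D|^2}\le2\Lambda^2 .
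\]
The first integral shows that $|Z_i'|\le C\Lambda$. Hence $|f|$ and $|Z_i-Y_i|$ are at most $C\Lambda\eta$, which is smaller than $|D|/2$. These bounds therefore hold in the whole window. By the second integral, dropping $f$ from the force changes the impulse by at most $C\Lambda^3\eta$. What remains is
\[
\frac1U\int_{-h}^h\frac{s\e+D/U}{r^3}\,ds=\frac{2D}{|D|^2}\Big(1+\frac{|D|^2}U\Big)^{-1/2}=\frac{2D}{|D|^2}+O(\Lambda/U),
\]
in agreement with~\eqref{jump}. Thus $\mathcal E\le C\Lambda^3\eta$ at the end of the window.

There are fewer than $N^2$ windows. By induction, the error outside the windows never exceeds $(C\Lambda^4)^{N^2}h\le U^{-1/4}$.
\end{proof}

\subsection{Biasymptotically quasiperiodic solutions}

Apply Proposition~\ref{hier} to every cluster of $\cP^-$ and of $\cP^+$. We obtain two stable families with the same positions $s_i\e$. Take a common exponent $c$, and let $\kappa=2c+1$. Fix a unit vector $\e'\perp\e$. In each partition, add $k\eps^{-\kappa}\e'$ to the velocities of the $k$-th cluster, and call the resulting velocities $\bar w_i^\pm\in\e^\perp$.

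Put $w_i^-=-\bar w_i^-$. After adding one vector to all the $\bar w_i^+$, we may assume that $\sum m_i\bar w_i^+=\sum m_iw_i^-$. Choose $w^+$ with this same total momentum, within $\eps^{\kappa+1}$ of $\bar w^+$, and such that~\eqref{cut} holds with $\delta=\eps^{\kappa+2}$. This is possible because each subset $\Sigma$ excludes only a proportion $O(\eps)$ of the available ball.

Lemma~\ref{broken} gives a broken motion with a moderate bound $\Lambda$. We take for $U$ a fixed power of $1/\eps$, so large that Lemma~\ref{encounter} applies and $U^{-1/4}\le\eps^{\kappa+1}$. Consider the moderate states
\[
\gamma^-=\big((s_i-\sigma_iS)\e,\ \sigma_iU\e+w_i^-\big)_i,\qquad
\gamma^+=\big((s_i+\sigma_iS)\e,\ \sigma_iU\e+\bar w_i^+\big)_i .
\]
Every cluster lies in $A$ or in $B$, so the terms containing $\sigma_i$ do not affect the internal states. This is where the hypothesis of the theorem is used.

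The state $\gamma^+$ satisfies~\eqref{out} for $\cP^+$. Indeed, for two clusters both in $A$ or both in $B$, the relative positions are parallel to $\e$, and the relative velocity is a nonzero integer multiple of $\eps^{-\kappa}\e'$. For a cluster in $A$ and a cluster in $B$, the relative speed is at least $U$, and the scalar product is $(S-\tau_{ab})U>0$. In the same way, $\gamma^-$ with its velocities reversed satisfies~\eqref{out} for $\cP^-$, and its internal state is stable.

Let $\mathcal O$ be the set of states at $\tau=-S$ with $\mathcal E(-S)\le U^{-1/2}$. By~\eqref{scaling}, it contains a ball of radius $U^{-2}$. So $\meas\mathcal O\ge\eps^{M_0}$ for some fixed $M_0$. It lies in the ball of radius $\eps^\kappa$ about $\gamma^-$. By Lemma~\ref{encounter}, the flow carries it without collision into the ball of radius $\eps^\kappa$ about $\gamma^+$.

We apply Proposition~\ref{outgoing} with $M=M_0+1$, forward at $\gamma^+$ and backward at $\gamma^-$. Since the flow preserves volume, $\mathcal S(\cP^-,\cP^+)$ contains a Borel subset of $\mathcal O$ of measure at least
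\[
\eps^{M_0}-C\eps^{M_0+1}.
\]
This is positive for small $\eps$, and Theorem~\ref{ThmA} is proved.\qed

\section{Proof of Corollary \ref{CorA}}

For the first statement take $A=\{N\}$. For the second, when $\cP$ has at least two clusters, take any one of them as $A$.

The case of one cluster follows from the classical recurrence argument of Schwarzschild and Hopf. Work in the centre of mass frame. Let $F$ be the set of points whose forward orbit stays in a given compact collision-free set. The time-one map $\phi$ sends $F$ into itself and preserves its finite measure. So almost every point of $F$ belongs to $\bigcap_{k\ge0}\phi^k(F)$ and has a bounded past. Countably many such sets $F$ cover $\mathcal S(\cP_{\rm free},\cP)$, whose points all have an unbounded past. Hence this set has measure zero, and so does its time reversal.\qed

\section{Proof of Theorem \ref{ThmB}}

By the Lagrangian neighbourhood theorem~\cite{Wei71}, $\varphi$ extends to a symplectic embedding $\Psi$ of a neighbourhood of $\T^n\times\{0\}$. The dynamics on the torus gives $H_\cP\circ\Psi=\mathrm{const}+\omega\cdot p+O(|p|^2)$. So $\Psi$ is a $\Lambda$-chart for some $\Lambda$. Since $\bar X$ is hyperbolic, Proposition~\ref{backward} applies with some $\beta$ and $T_0$, for every $T\ge T_0$.

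The states at time $T_0$ of the resulting solutions lie in a compact collision-free set. Take a limit point as $T\to+\infty$. By continuous dependence on initial conditions, its solution satisfies~\eqref{backest} for all $t\ge T_0$.\qed

\appendix

\section{The KAM theorem with polynomial constants}\label{AppA}

We use the classical theorem in the following form.

\begin{proposition}\label{KAM}
For every $n\ge2$ there are $C_1,C_2$ with the following property. Let $\Lambda\ge2$, and let $h(I)$ and $f(\theta,I)$ be real analytic on the complex domain $|I|,|\operatorname{Im}\theta|<1/\Lambda$. Assume that
\[
|h|\le\Lambda,\qquad|h''(0)^{-1}|\le\Lambda,\qquad |f|\le\mu\le\Lambda^{-C_2}.
\]
Then, up to a set of measure $\mu^{1/10}$, the set $\T^n\times\{|I|_\infty\le\Lambda^{-C_1}\}$ is covered by a compact union of Lagrangian invariant tori $(q+u(q),I_0+w(q))$ of $h+f$. The flow is linear in $q$, and $|u|,|w|\le\mu^{1/10}$ on $|\operatorname{Im}q|<1/(2\Lambda)$.
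\end{proposition}

\begin{proof}
We follow the constants in~\cite[Section 2]{Pos01}; here $C$ depends only on $n$. By Cauchy's estimates, $h'$ has an inverse on a complex ball of radius $\Lambda^{-C}$ about $h'(0)$, with derivative at most $\Lambda^C$. Write $I=(h')^{-1}(\omega)+I'$ with $|I'|<r=\mu^{1/2}$. The Hamiltonian becomes $\mathrm{const}+\omega\cdot I'+P$, with $|P|\le\Lambda^C\mu$.

Take the strip width $s=1/\Lambda$, the Diophantine constant $\alpha=\mu^{1/8}$ and the Diophantine exponent $n$. Theorem A of~\cite{Pos01} requires that $\delta=|P|/(\alpha rs^{n+1})$ be small, and that $\alpha s^{n+1}$ not exceed the width of the complex frequency domain. Both conditions hold, and $\delta\le\Lambda^C\mu^{3/8}$. That theorem gives a Lagrangian invariant torus for each $\alpha$-Diophantine frequency at distance at least $\alpha$ from the boundary. Its difference from the unperturbed torus is at most $\Lambda^C\delta$ on the strip of width $s/2$, with Lipschitz constant at most $\Lambda^C\delta/\alpha$ in the frequency.

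The union of the tori is thus the image of the corresponding unperturbed tori under a map that differs from the identity by $\Lambda^C\mu^{1/4}$ in the Lipschitz norm. The excluded actions have measure at most $\Lambda^C\alpha$. The statement follows for $C_2$ large.
\end{proof}

\section{Hierarchical clusters}\label{AppB}

We prove Proposition~\ref{hier}. For three bodies, KAM tori in the hierarchical regime were constructed by F\'ejoz~\cite{Fe02} in the plane and by Zhao~\cite{Zhao} in space. Zhao builds on the quadrupolar analysis of Lidov and Ziglin~\cite{LZ76}. Our use of Deprit's variables with separated scales follows Clarke, F\'ejoz and Guardia~\cite{CFG}. We need any number of bodies, and a remainder smaller than any power of $\eps$.

\subsection{Variables}

Number the bodies of the cluster $0,\dots,l$ in increasing order. Body $k$ is at $\eps^{-2\nu_k}\e$, where the $\nu_k$ are positive integers with $\nu_{k+1}\ge3\nu_k$. We may assume $l\ge1$. Let $r_k$ be the vector from the centre of mass of the bodies $0,\dots,k-1$ to body $k$. Put
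\[
\bar m_k=m_0+\dots+m_k,\quad \mu_k=\frac{m_k\bar m_{k-1}}{\bar m_k},\quad r_k=\eps^{-2\nu_k}\hat r_k,\quad \pi_k=\mu_k\dot r_k=\eps^{\nu_k}\hat\pi_k .
\]
In these Jacobi variables the Hamiltonian of the cluster is
\begin{equation}\label{jacobi}
H=\sum_{k=1}^l\eps^{2\nu_k}K_k+\sum_{k=2}^lW_k,\qquad K_k=\frac{|\hat\pi_k|^2}{2\mu_k}-\frac{m_k\bar m_{k-1}}{|\hat r_k|}.
\end{equation}
The function $W_k$ is invariant under rotations, and analytic in $(\hat r_1,\dots,\hat r_k,\eps)$ near $\eps=0$. With $\lambda_k=6\nu_k-4\nu_{k-1}$, its expansion begins with the quadrupole:
\begin{equation}\label{quad}
W_k=\eps^{\lambda_k}\left(-m_k\mu_{k-1}\frac{3(\hat r_{k-1}\cdot\hat r_k)^2-|\hat r_{k-1}|^2|\hat r_k|^2}{2|\hat r_k|^5}+O(\eps)\right).
\end{equation}
Note that
\begin{equation}\label{orders}
2\nu_1<2\nu_2<\lambda_2<2\nu_3<\lambda_3<\cdots .
\end{equation}

Let $(L_k,\ell_k)$ be the Delaunay action and the mean anomaly of the $k$-th Kepler ellipse. Let $C_k=r_k\times\pi_k$ and $G_k=|C_k|$. In the plane we take all ellipses positively oriented, and use Delaunay's variables $(L_k,\ell_k,G_k,g_k)$, where $g_k$ is the argument of the pericentre.

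In space, put $\Sigma_k=C_1+\dots+C_k$, $\Gamma_k=|\Sigma_k|$ and $\Gamma_0=\Sigma_l\cdot\e$. Define the nodes
\[
n_k=\Sigma_k\times C_k\quad(2\le k\le l),\qquad n_{l+1}=\e\times\Sigma_l,\qquad n_1=n_2 .
\]
Let $\gamma_k$ be the angle about $C_k$ from $n_k$ to the $k$-th pericentre. For $2\le k\le l$, let $\psi_k$ be the angle about $\Sigma_k$ from $n_{k+1}$ to $n_k$. Let $\psi_0$ be the longitude of $n_{l+1}$ in $\e^\perp$. The pairs $(L_k,\ell_k)$, $(G_k,\gamma_k)$ and $(\Gamma_k,\psi_k)_{k\ne1}$ are analytic symplectic coordinates wherever the eccentricities lie in $(0,1)$ and the nodes do not vanish~\cite{Dep83,CP11a}. We make the linear symplectic change
\[
\Theta_{k-1}=\Gamma_k-G_k,\qquad\vartheta_{k-1}=\psi_k,\qquad g_k=\gamma_k+\psi_k\quad(2\le k\le l),\qquad g_1=\gamma_1 .
\]
The angle $i_{k-1}$ between $\Sigma_{k-1}$ and $C_k$, and the angle $j_k$ between $\Sigma_k$ and $C_k$, satisfy
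\begin{equation}\label{triangle}
\cos i_{k-1}=\frac{\Theta_{k-1}}{\Gamma_{k-1}}+\frac{\Theta_{k-1}^2-\Gamma_{k-1}^2}{2\Gamma_{k-1}G_k},\qquad \sin j_k=\frac{\Gamma_{k-1}}{\Gamma_k}\sin i_{k-1}.
\end{equation}
The Hamiltonian does not depend on $(\Gamma_0,\psi_0)$. We leave this pair aside until the end.

From now on $L_k,G_k,\Theta_k$ denote these actions multiplied by $\eps^{\nu_k}$. We write $y$ for the vector of scaled actions and $\theta$ for the angles. A pair with index $k$ enters the Poisson bracket with the factor $\eps^{\nu_k}$, and we say that it has \emph{weight} $\nu_k$. The function $K_k$ is a negative multiple of $L_k^{-2}$.

By~\eqref{triangle}, $\cos i_{k-1}=\Theta_{k-1}/G_{k-1}+O(\eps)$ and $j_k=O(\eps)$. Both angles are analytic in $(y,\eps)$ near $\eps=0$ where $|\Theta_{k-1}|<G_{k-1}$. The orbital frames are products of rotations through these angles and the angular variables. Hence $H$ is analytic in $(\theta,y,\eps)$. By rotation invariance, $W_k$ depends only on the pairs
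\begin{equation}\label{level}
(L_j,\ell_j),\quad(G_j,g_j),\quad(\Theta_{j-1},\vartheta_{j-1}),\qquad j\le k .
\end{equation}

Our positions give $\hat r_k=(1+O(\eps))\e$. We choose $\hat\pi_k\perp\e$, independent of $\eps$, so that $(\e,\hat\pi_k)$ is the pericentre of an ellipse of eccentricity $e_k$. In space we let $\hat\pi_k$ and $\hat\pi_{k+1}$ form the angle $i_k$. We take $e_k=1/2$ and $i_k=\pi/3$, except that in space, for $l\ge2$, the values $e_1,i_1$ are chosen below. This defines the velocities $w_i\perp\e$, and a state $z^\eps$ with scaled actions $y_*+O(\eps)$ for a fixed $y_*$.

If $l=1$, then $H$ depends only on $L_1$, and $z^\eps$ is stable with $u=w=0$. Assume from now on that $l\ge2$.

\subsection{The quadrupolar terms}

At $\eps=0$, the ellipse $k-1$ has inclination $i_{k-1}$ and argument of pericentre $g_{k-1}$ relative to the plane of the ellipse $k$. In the plane we set $i_{k-1}=0$. The average over $\ell_{k-1},\ell_k$ of the leading coefficient in~\eqref{quad} is the classical expression
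\begin{equation}\label{kozai}
-c_k\frac{L_{k-1}^4}{L_k^3G_k^3}\,\cK(e_{k-1},i_{k-1},g_{k-1}),\qquad
\cK=(2+3e^2)(2-3\sin^2i)+15e^2\sin^2i\cos2g,
\end{equation}
with $c_k>0$. We now replace $\cK$ by a function $\cK_k$ of the actions, and call $Q_k$ the function obtained from~\eqref{kozai}. We single out some actions, called \emph{intermediate}, and check that at $y_*$
\begin{equation}\label{nondeg}
\cK_k\ne0,\qquad\nabla\cK_k\text{ is Diophantine},\qquad\det\Big(\cK_k''-\frac{3}{4\cK_k}\nabla\cK_k\otimes\nabla\cK_k\Big)\ne0 .
\end{equation}
The derivatives are taken in the intermediate actions, and a nonzero number counts as Diophantine. By a Schur complement, \eqref{nondeg} implies that the Hessian of $Q_k$ in the intermediate actions and $G_k$ is invertible.

\emph{The plane, $k\ge3$.} There is no intermediate action, and $\cK_k=4+6e_{k-1}^2>0$.

\emph{The plane, $k=2$.} The intermediate action is $G_1$. We have $\cK_2=10-6u^2$ with $u=G_1/L_1\in(0,1)$, and~\eqref{nondeg} holds.

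\emph{Space, $k\ge3$.} The intermediate action is $\Theta_{k-1}$. Averaging over $g_{k-1}$ gives $\cK_k=(2+3e_{k-1}^2)(3u^2-1)$, with $u=\Theta_{k-1}/G_{k-1}$. Condition~\eqref{nondeg} holds at $u=1/2$.

\emph{Space, $k=2$.} Put $u_1=1-G_1/L_1$ and $u_2=(G_1-\Theta_1)/L_1$. Then $e_1^2=2u_1-u_1^2$ and $\cos i_1=1-u_2/(1-u_1)$. So $\cK$ is analytic near $u=0$, and
\[
\cK=4+12(u_1-u_2)-6u_1^2-48u_1u_2+6u_2^2+60u_1u_2\cos2g_1+O(|u|^3).
\]
Fix $L_1$ and $\Theta_1$, and hence $u_1+u_2$. For small $u$, the level curves of $\cK$ are graphs over $g_1$, and $u_1=0$ and $u_2=0$ are among them. Let $\bar u$ and $\bar G_1$ be the means of $u$ and $G_1$ over $g_1$ on such a curve. Since $u=\bar u+O(|\bar u|^2)$, the value of $\cK$ on the curve is
\[
\cK_2=4+12(\bar u_1-\bar u_2)-6\bar u_1^2-48\bar u_1\bar u_2+6\bar u_2^2+O(|\bar u|^3).
\]
At $\bar u=0$ the Hessian $\cK_2''$ is invertible, and the determinant in~\eqref{nondeg}, computed in $\bar u$, is
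\[
\det\begin{pmatrix}-39&-21\\-21&-15\end{pmatrix}=144 .
\]
Hence~\eqref{nondeg} holds for almost every small $\bar u$ with $\bar u_1,\bar u_2>0$. We fix one such value, and take for $(e_1,i_1)$ the point $g_1=0$ of its curve. This is consistent with our state, in which the node and the pericentre are both parallel to $\e$.

The generating function $L_1\ell_1+\Theta_1\vartheta_1+\int_0^{g_1}G_1\,dg$ defines an analytic symplectic change of the three pairs of weight $\nu_1$. It does not depend on $\eps$, its new actions are $L_1,\bar G_1,\Theta_1$, and it only translates $\ell_1$ and $\vartheta_1$. We make this change and keep the old names. The intermediate actions are $G_1$ and $\Theta_1$. For fixed $L_1$ they are related to $L_1\bar u$ by a unimodular affine map, which preserves~\eqref{nondeg}.

\subsection{Homological Equation}

We work with formal series in $y-y_*$ and $\eps$, with finitely many negative powers of $\eps$, whose coefficients are real analytic functions of the angles. In this subsection and the next, $O(\eps^a)$ denotes a series containing only powers of $\eps$ that are at least $a$.

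Split the angles as $(\theta',\phi,\theta'')$, and consider only series independent of $\theta'$. Let $\nu$ be the least weight of the angles $(\phi,\theta'')$, and let $\langle\cdot\rangle$ be the average over $\phi$.

\begin{lemma}\label{average}
Let $H_0$ be independent of the angles. Assume that its frequencies are
\[
\dot\phi=\eps^p(\omega+\cdots),\qquad\dot\theta''=O(\eps^{p+1}),
\]
where $\omega$ is Diophantine and the dots denote a power series vanishing at $(y,\eps)=(y_*,0)$. For each $F=O(\eps^{p-\nu+1})$ there is $\chi=O(\eps^{1-\nu})$ such that
\[
e^{\{\cdot,\chi\}}(H_0+F)=H_0+\mathcal N(F)
\]
is independent of $\phi$. Moreover:
\begin{enumerate}
\item $\mathcal N(0)=0$, and $F-F'=O(\eps^a)$ implies $\mathcal N(F)-\mathcal N(F')=\langle F-F'\rangle+O(\eps^{a+1})$.
\item Suppose that $F$ depends only on some of the conjugate pairs, and that the frequencies of their angles depend only on these pairs. Then so does $\mathcal N(F)$.
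\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\mathcal L\chi=\{\chi,H_0\}$ equals $\eps^p(\omega\cdot\partial_\phi+\mathcal L_1)$, where $\mathcal L_1$ commutes with $\langle\cdot\rangle$ and raises the total degree in $(y-y_*,\eps)$. On series with zero average, $\mathcal L$ is therefore inverted by a Neumann series. The inverse lowers the order in $\eps$ by $p$.

Put $f=\mathcal L\chi$ and $D=\{\cdot,\chi\}$. Then
\[
e^D(H_0+F)=H_0-f+F+\mathcal R,\qquad\mathcal R=\sum_{j\ge1}D^j\Big(\frac F{j!}-\frac f{(j+1)!}\Big).
\]
If $f$ and $F$ are $O(\eps^{p-\nu+1})$, then $D$ raises the order in $\eps$. Changing $f$ or $F$ by $O(\eps^a)$ then changes $\mathcal R$ by $O(\eps^{a+1})$. So the equation
\[
f=F+\mathcal R-\langle F+\mathcal R\rangle
\]
is solved by iteration from $f=0$, and $\mathcal N(F)=\langle F+\mathcal R\rangle$. Both properties hold at each step of the iteration.
\end{proof}

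\subsection{Normal form}

We eliminate the angles in the order of their speeds, $\theta'$ being those already eliminated. First we eliminate $\ell_1$, with $H_0=\sum\eps^{2\nu_j}K_j$, $F=\sum W_j$, $p=3\nu_1$ and $\nu=\nu_1$. Then, for $k=2,\dots,l$, we perform three steps.
\begin{itemize}
\item[(a)] Eliminate $\ell_k$. Here $H_0=\sum_j\eps^{2\nu_j}K_j+\sum_{j<k}W_j$, $F=\sum_{j\ge k}W_j$, $p=3\nu_k$ and $\nu\ge\nu_{k-1}$.
\item[(b)] Eliminate the angles conjugate to the intermediate actions of $Q_k$, if there are any. We first move $\eps^{\lambda_k}Q_k$ from $F$ to $H_0$, so that $F=O(\eps^{\lambda_k+1})$. Here $p=\lambda_k+\nu_{k-1}$ and $\nu=\nu_{k-1}$.
\item[(c)] Eliminate $g_k$, with the same splitting as in (b). Here $p=\lambda_k+\nu_k$ and $\nu=\nu_k$.
\end{itemize}

At each step, write $F=\sum F_j$, where $F_j$ comes from $W_j$. We replace $F_j$ by
\[
\mathcal N\Big(\sum_{i\le j}F_i\Big)-\mathcal N\Big(\sum_{i<j}F_i\Big).
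\]
By Lemma~\ref{average}, the Hamiltonian keeps the form~\eqref{jacobi}. The new $W_j$ is $O(\eps^{\lambda_j})$, its leading coefficient is the average of the old one, and it still has the dependence~\eqref{level}. In particular, the $W_j$ with $j<k$ are independent of the angles when step (a) begins. After step (a), the leading coefficient of $W_k$ is $Q_k$.

Let us check the hypotheses of the lemma. For $\ell_1$ and in step (a), $\omega$ is a nonzero Kepler frequency, and the condition on $F$ follows from $\lambda_k>3\nu_k$. In steps (b) and (c), $\omega$ is Diophantine by~\eqref{nondeg}. The only angles in $\theta''$ with nonzero frequency are the later mean anomalies, and $g_k$ in step (b). Their frequencies are $O(\eps^{p+1})$, because
\[
3\nu_{k+1}>\lambda_k+\nu_k>\lambda_k+\nu_{k-1}>3\nu_k>3\nu_1 .
\]

We end with a series independent of all the angles,
\[
h=\sum_k\eps^{2\nu_k}K_k+\sum_k\eps^{\lambda_k}\big(Q_k+O(\eps)\big).
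\]
Order its terms as in~\eqref{orders}. Attach the action $L_k$ to $K_k$, and attach the intermediate actions and $G_k$ to $Q_k$. Each term depends only on its own actions and on those of the preceding terms. Divide each row of $h''$ by the power of $\eps$ of the term to which its action is attached. At $(y_*,0)$ the resulting matrix is block triangular, and its diagonal blocks are invertible by~\eqref{nondeg}.

\subsection{Proof of Proposition \ref{hier}}

Fix a large $M$. In this subsection the implied constants may depend on $M$. Truncate the successive formal Hamiltonians at total degree $M$, and each generator $\chi$ at a sufficiently high total degree.

Consider the vector field of a truncated generator. It does not depend on $\theta'$. Its $\theta'$ components are $\eps^{-\nu_l}$ times analytic functions, and its other components are $\eps$ times analytic functions. Its time-one map and the inverse map are therefore defined on a fixed complex neighbourhood of $\{y=y_*\}$. They are real and symplectic, move $y$ by $O(\eps)$, and have Lipschitz constants $O(\eps^{-\nu_l})$.

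The truncated Hamiltonian to which this map is applied does not depend on $\theta'$. So the composition is analytic in $(\theta,y,\eps)$, and its Taylor series is given by $e^{\{\cdot,\chi\}}$. It differs from the next truncated Hamiltonian by $O((|y-y_*|+\eps)^M)$.

There are at most $3l$ such maps. Under their composition, $z^\eps$ is the image of a real point with actions $y^\eps=y_*+O(\eps)$. The composition is holomorphic on the complex neighbourhood of $\{y=y^\eps\}$ of width $\eps^{3l\nu_l+1}$. There it transforms $H$ into $h_M(y)+O(\eps^M)$, where $h_M$ is the truncation of $h$. The triangular structure above gives $|h_M''(y^\eps)^{-1}|=O(\eps^{-\lambda_l})$.

Now return to unscaled actions, centred at $y^\eps$. The coordinate map, $h_M$, the inverse Hessian and the inverse width of the domain are bounded by a power $\Lambda$ of $1/\eps$. The exponent does not depend on $M$, since one more factor $1/\eps$ absorbs the constants. Cauchy's estimates give (S1) and (S2), and Proposition~\ref{KAM} with $\mu=\eps^{M-1}$ gives (S3). The orders obtained in (S2) and (S3) tend to infinity with $M$.

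In space, we finally take the product with the pair $(\Gamma_0,\psi_0)$ near $\Gamma_0=0$. The circles $\Gamma_0=\mathrm{const}$ are invariant with frequency zero, so (S1)--(S3) are preserved. Hence $z^\eps$ is stable.\qed

\end{document}
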